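\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amssymb,amsmath,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newenvironment{clproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}
\newcommand{\cG}{\mathcal G}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\tr}{^{\mathsf T}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Polynomial chi-boundedness of graph classes\\ excluding a vertex-minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A class of graphs is \emph{polynomially $\chi$-bounded} if every induced subgraph of a member has chromatic number at most a fixed polynomial in its clique number. We prove that, for every graph $H$, the graphs with no vertex-minor isomorphic to $H$ form a polynomially $\chi$-bounded class. This answers a question of Kim, Kwon, Oum, and Sivaraman. It strengthens the $\chi$-boundedness theorems of Choi, Kwon, Oum, and Wollan for wheels and of Davies for arbitrary $H$.
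\end{abstract}

\section{Introduction}

Throughout, graphs are finite and have no loops or parallel edges. We write $\chi(G)$ for the chromatic number and $\omega(G)$ for the clique number of a graph $G$.

A class is \emph{$\chi$-bounded}, in the sense of Gy\'arf\'as~\cite{Gyarfas}, if some function $f$ satisfies $\chi(G)\le f(\omega(G))$ for all induced subgraphs $G$ of its members. It is \emph{polynomially $\chi$-bounded} if $f$ can be chosen to be a polynomial. Bria\'nski, Davies, and Walczak~\cite{BDW} showed that the second property is strictly stronger.

The \emph{vertex-minors} of a graph are the graphs obtained from it by local complementations and vertex deletions; see Section~\ref{sec:prelim}. The basic class closed under these operations is the class of \emph{circle graphs}, which record the crossings among chords of a circle.

\begin{theorem}[Davies and McCarty~\cite{DM}]\label{thm:circle}
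Every circle graph $G$ satisfies $\chi(G)\le 7\omega(G)^2$.
\end{theorem}

Geelen conjectured that excluding any fixed graph $H$ as a vertex-minor gives a $\chi$-bounded class. This was proved for the wheel $W_5$ by Dvo\v r\'ak and Kr\'al'~\cite{DK}, for fans by I.~Choi, Kwon, and Oum~\cite{CKO}, and for all wheels by H.~Choi, Kwon, Oum, and Wollan~\cite{CKOW}. Davies~\cite{Davies} then proved the whole conjecture, and Hickingbotham, Illingworth, Micek, and Walczak~\cite{HIMW} recently rederived his theorem. These results leave the following question open.

\begin{question}[Kim, Kwon, Oum, and Sivaraman~\cite{KKOS}]\label{q:poly}
Is the class of graphs with no $H$ vertex-minor polynomially $\chi$-bounded for every graph $H$?
\end{question}

A positive answer was known in these cases.
\begin{enumerate}[(I)]
\item $H$ is a cycle~\cite{KKOS}. The same paper shows that $1$-joins preserve polynomial $\chi$-boundedness. With Theorem~\ref{thm:circle} and a decomposition theorem of Geelen (see~\cite{DK}), this also covers $H=W_5$.
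\item $H$ is a circle graph. Geelen, Kwon, McCarty, and Wollan~\cite{GKMW} proved that the class then has bounded rank-width, and Bonamy and Pilipczuk~\cite{BP} proved that such classes are polynomially $\chi$-bounded.
\end{enumerate}

We answer Question~\ref{q:poly} for all $H$.

\begin{mainthm}
For every graph $H$, there is an integer $c$ such that every graph $G$ with no $H$ vertex-minor satisfies $\chi(G)\le\omega(G)^c$.
\end{mainthm}

The exponent has to depend on $H$, even for wheels (Proposition~\ref{prop:lower}). Our proof uses Theorem~\ref{thm:circle}, but not the theorem of Davies, (I), or (II). It is also independent of the structure theorem for vertex-minors of Geelen, McCarty, and Wollan, which is announced as forthcoming in~\cite{BGMMW}. We do not settle the analogous question for pivot-minors, also raised in~\cite{KKOS}. Among other things, our argument needs bounded VC-dimension, which fails for the pivot-minor-closed class of bipartite graphs.

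Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} outlines the proof. Sections~\ref{sec:repetition} and~\ref{sec:substitution} contain two lemmas that do not involve vertex-minors. Section~\ref{sec:manufacturing} develops a method for finding vertex-minors in graphs made of many copies of one piece. Section~\ref{sec:towers} applies it to structures called towers, and Section~\ref{sec:main} deduces the main theorem.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$. All linear algebra is over $\FF$. The adjacency matrix of the graph $G$ under discussion is denoted by $A$, and $\omega(X)$ means $\omega(G[X])$.

A vertex $z\notin\{u,v\}$ \emph{distinguishes} $u$ and $v$ if $A(z,u)\ne A(z,v)$. A vertex $z$ outside a nonempty set $X$ is \emph{pure} to $X$ if it distinguishes no two vertices of $X$. We then write $A(z,X)$ for the common value, and call $z$ \emph{complete} or \emph{anticomplete} to $X$ according as this value is $1$ or $0$. A set is a \emph{module} if all vertices outside it are pure to it. A \emph{leveling} is a sequence $L_0,\ldots,L_t$ of disjoint vertex sets with $|L_0|=1$ in which, for $i\ge1$, each vertex of $L_i$ has a neighbor in $L_{i-1}$ and none in $L_0\cup\cdots\cup L_{i-2}$.

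We use two facts without comment. The chromatic number of a union of graphs is at most the product of their chromatic numbers. A finite partial order whose chains have at most $q$ elements splits into $q$ antichains.

The \emph{local complementation} $G*v$ is obtained by reversing the adjacency of every pair of neighbors of $v$. For an edge $uv$, the \emph{pivot} $G\wedge uv$ is $G*u*v*u$.

\medskip
\emph{We fix a graph $H$ with $h\ge1$ vertices, and let $\cG$ be the class of graphs with no $H$ vertex-minor. A \emph{constant} is a positive integer depending only on $H$.}
\medskip

The following description of vertex-minors by Schur complements is standard.

\begin{lemma}\label{lem:schur}
Let $(S,T)$ be a partition of $V(G)$, and let $M$ be a nonsingular symmetric matrix that agrees with $A[S,S]$ off the diagonal. Then the graph on $T$ given by the off-diagonal entries of $A[T,T]+A[T,S]M^{-1}A[S,T]$ is a vertex-minor of $G$.
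\end{lemma}
\begin{proof}
Assume $S\ne\emptyset$, and replace $A[S,S]$ by $M$ in $A$. If $M(s,s)=1$ for some $s$, then the Schur complement at $\{s\}$ represents $G*s-s$ off the diagonal. Otherwise $S$ contains an edge $ss'$, and the Schur complement at $\{s,s'\}$ represents $G\wedge ss'-\{s,s'\}$. In either case the part indexed by the rest of $S$ is nonsingular. Schur complements can be taken in stages, so induction applies.
\end{proof}

A family of sets \emph{shatters} $X$ if every subset of $X$ is the intersection of $X$ with a member. Its \emph{VC-dimension} is the largest size of a shattered set. The VC-dimension of a graph is that of its family of neighborhoods.

\begin{lemma}\label{lem:vc}
There is a constant $d$ such that every graph in $\cG$ has VC-dimension at most $d$.
\end{lemma}
\begin{proof}
A hereditary class of unbounded VC-dimension contains all bipartite graphs, all split graphs, or all complements of bipartite graphs~\cite{BLLPT}. We show that $\cG$ omits a graph of each sort.

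Subdividing every edge of $H$ once gives a bipartite graph, and local complementations at the new vertices recover $H$. Subdividing every edge of the complement of $H$ once, and then making $V(H)$ a clique, gives a split graph from which $H$ is recovered in the same way. Finally, add to this split graph a vertex $v$ adjacent to exactly the subdividing vertices. Local complementation at $v$ gives the complement of a bipartite graph, and this graph has an $H$ vertex-minor.
\end{proof}

\begin{theorem}[Chudnovsky and Oum~\cite{CO}]\label{thm:eh}
There is a constant $e$ such that every $G\in\cG$ has a clique or an independent set of size at least $|V(G)|^{1/e}$.
\end{theorem}

The constants $d$ and $e$ are fixed from now on.

\section{Overview of the approach}\label{sec:overview}

As in~\cite{CKOW} and~\cite{Davies}, we surround a vertex set $U$ by many nested structures, each with a set $Y_i$ attached to $U$. In those papers each $Y_i$ dominates $U$. Here we instead consider the graph $F$ of those edges in $U$ whose ends are \emph{distinguished} by a vertex of every $Y_i$. We call the whole structure a tower, and the number of sets $Y_i$ its height.

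The first part of the argument shows that a polynomial bound on $\chi(F)$ for towers of height $m+1$ gives one for towers of height $m$ (Proposition~\ref{prop:descent}). It adapts the delayed decompositions that Bourneuf and Thomass\'e~\cite{BT} introduced for graphs of bounded twin-width. It also uses a weighted form of the substitution theorem of Chudnovsky, Penev, Scott, and Trotignon~\cite{CPST}. At height $0$ we may take $F=G$, so it remains to treat one constant height of our choice.

For this we divide the vertices into a bounded number of types, so that every small configuration can be repeated arbitrarily often in some tower. By Ramsey's theorem, the adjacency between different copies is described by a bilinear form. Certain vertex-minor operations inside one copy then act as Gaussian elimination and leave all other copies unchanged. Bounded VC-dimension severely limits what these operations can produce.

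We draw two conclusions. First, the vertices that distinguish the ends of an edge must induce half graphs between their copies (Proposition~\ref{prop:nonorth}). Second, these half graphs arrange the distinguishing vertices along a line, on which the vertices of $U$ of a given type behave either as points or as intervals (Proposition~\ref{prop:line}). In the first case we color a comparability graph. In the second we color a few comparability graphs and at most one circle graph.

\section{Repetition lemma}\label{sec:repetition}

A \emph{pattern} is a graph in which each vertex carries an integer, its \emph{mark}, together with an equivalence relation on the vertices. Let $G$ be a graph in which some vertices carry marks. A \emph{copy} of a pattern is an embedding of it as an induced subgraph of $G$ that preserves marks. A vertex of $G$ \emph{splits} a copy if it belongs to the copy or distinguishes two equivalent vertices of the copy. Copies are \emph{independent} if no vertex of one splits another.

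The next proof combines fractional domination with VC-dimension, an idea used for tournaments by Alon, Brightwell, Kierstead, Kostochka, and Winkler~\cite{ABKKW}. It relies on two known results.
\begin{itemize}
\item If the underlying graph of a digraph has independence number $\alpha$, then its vertices can be given nonnegative weights of total at most $2\alpha$ so that every closed in-neighborhood has weight at least~$1$ (Harutyunyan, Le, Newman, and Thomass\'e~\cite{HLNT}).
\item The minimum size of a transversal of a finite set family is bounded by a function of its VC-dimension and the minimum weight of a fractional transversal (Haussler and Welzl~\cite{HW}).
\end{itemize}

\begin{lemma}[Repetition lemma]\label{lem:repetition}
For all positive integers $K$ and $n$, there is an integer $N$ with the following property. If a pattern with at most $K$ vertices does not have $n$ independent copies in a marked graph $G\in\cG$, then there is a set $S$ of at most $N$ vertices such that every copy is split by a vertex of $S$.
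\end{lemma}
\begin{proof}
Form a digraph on the copies, with an arc from $\varphi$ to $\psi\ne\varphi$ if a vertex of $\varphi$ splits $\psi$. Its independence number is less than $n$, so it has weights as above of total at most $2n$. Give each vertex of $G$ the total weight of the copies containing it. These weights sum to at most $2Kn$. For every copy $\psi$, the set $S_\psi$ of vertices that split $\psi$ has weight at least $1$.

For $X\subseteq V(G)$, the set $S_\psi\cap X$ is determined by the sets $\{v\}\cap X$ and $N_G(v)\cap X$ for the vertices $v$ of $\psi$. By the Sauer--Shelah lemma there are at most $(|X|+1)^{(d+1)K}$ possibilities. So the VC-dimension of the family of sets $S_\psi$ is bounded in terms of $d$ and $K$, and the family has a transversal of bounded size.
\end{proof}

\section{Weighted substitution lemma}\label{sec:substitution}

The following lemma isolates the form of the argument of~\cite{CPST} that we need.

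\begin{lemma}\label{lem:substitution}
Let $F$ be a graph and $c\ge1$. Consider a finite rooted tree of nonempty subsets of $V(F)$, with root $V(F)$, in which the children of each non-leaf node $X$ partition $X$. Let $F_X$ be the graph on $X$ formed by the edges of $F$ between different children. Suppose that the nodes have positive weights, that $\chi(F[X])\le\wt(X)$ for every leaf $X$, and that the following hold for every other node $X$.
\begin{enumerate}[(1)]
\item Each child $x$ has $\wt(x)\le\wt(X)$, and distinct children $x,x'$ joined by an edge of $F$ have $\wt(x)+\wt(x')\le\wt(X)$.
\item For every real $\tau\ge1$, the union of the children of weight greater than $\wt(X)/\tau$ induces a subgraph of $F_X$ with chromatic number at most $\tau^c$.
\end{enumerate}
Then $\chi(F[X])\le\wt(X)^{2c+3}$ for every node $X$.
\end{lemma}
\begin{proof}
Put $a=2c+3$ and use induction from the leaves, whose weights are at least $1$. Let $X$ be a non-leaf node of weight $W$. For $j\ge1$, let $X_j$ be the union of its children with weight in $(2^{-j-1}W,2^{-j}W]$. By (2) and induction,
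\[\chi(F[X_j])\le 2^{(j+1)c}(2^{-j}W)^a\le 8^{-j}W^a.\]
Color the sets $X_j$ optimally with disjoint palettes from $\{1,\ldots,\lfloor W^a\rfloor\}$. For each $i\ge1$, the sets $X_j$ with $j\ge i$ together use at most $2^{-i-1}W^a$ colors.

The remaining children have weight greater than $W/2$, so no edge joins two of them. Let $x$ be one of them, of weight $(1-\eta)W$. By (1), its neighbors in $X\setminus x$ lie in sets $X_j$ with $2^{-j-1}<\eta$, and hence use at most $\eta W^a$ colors. Since $\chi(F[x])\le(1-\eta)^aW^a\le(1-\eta)W^a$, the other colors suffice for $x$.
\end{proof}

\section{Manufacturing vertex-minors}\label{sec:manufacturing}

We begin with a variant of \cite[Lemma~6.4]{CKOW} that records where the local complementations take place. It is proved in the same way, from the following fact.

\begin{lemma}[I.~Choi, Kwon, and Oum~\cite{CKO}]\label{lem:connected}
If $v$ is a vertex of a connected graph $G$ with at least two vertices, then at least one of $G-v$ and $G*v-v$ is connected.
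\end{lemma}

\begin{lemma}\label{lem:hub}
For every $n$, there is $N$ such that the following holds. Let $L_0,\ldots,L_t$ be a leveling with $t\ge1$, let $Z=L_0\cup\cdots\cup L_{t-1}$, and let $W\subseteq L_t$ have size at least $N$. Then, after suitable local complementations at vertices of $Z$, some vertex of $Z$ has at least $n$ neighbors in $W$.
\end{lemma}
\begin{proof}
Deletions can be postponed to the end, so we allow them. We may assume that each vertex of $Z$ has fewer than $n$ neighbors in $W$, and so $t\ge2$. Take a minimal set $S\subseteq L_{t-1}$ dominating $W$. Then $|S|\ge N/n$, and each $s\in S$ has a neighbor $w_s\in W$ with no other neighbor in $S$. Keep only the vertices $w_s$ and the connected set $L_0\cup\cdots\cup L_{t-2}\cup S$. Use Lemma~\ref{lem:connected} to remove the vertices of $L_0\cup\cdots\cup L_{t-2}$ one at a time while keeping that set connected. No adjacency at a vertex $w_s$ changes.

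Now $S$ is connected. For large $N$ it contains an induced clique, star, or path on $n+1$ vertices, and we delete the rest of $S$. A clique becomes a star after one local complementation. In a star, local complementations at the leaves $s$ join the center to the corresponding vertices $w_s$. In a path $s_1\cdots s_{n+1}$, local complementations at $s_1,\ldots,s_n$ in this order join $s_{n+1}$ to $w_{s_1},\ldots,w_{s_n}$.
\end{proof}

\subsection{From repeated blocks}

A \emph{frame} consists of a finite-dimensional vector space $E$, a bilinear form $\beta$ on $E$, a possibly empty graph $\Gamma$ called the \emph{base}, and a linear map $\zeta:E\to\FF^{V(\Gamma)}$. The form $\beta$ need not be symmetric. We put
\[\sigma(s,t)=\beta(s,t)+\beta(t,s),\]
and call $s$ and $t$ \emph{orthogonal} if $\sigma(s,t)=0$.

A \emph{block} is a graph $B$ in which each vertex $x$ has a \emph{label} $\lambda x\in E$. A \emph{sub-block} is an induced subgraph with the same labels. The \emph{product} $B_1\cdots B_n$ is the block obtained from disjoint copies of $B_1,\ldots,B_n$ by setting $A(x,y)=\beta(\lambda x,\lambda y)$ whenever $x\in B_i$, $y\in B_j$, and $i<j$. We write $\Gamma(B)$ for the graph obtained from the disjoint union of $\Gamma$ and $B$ by joining each $x\in B$ to the support of $\zeta(\lambda x)$.

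A set of blocks is \emph{safe} if $\Gamma(B_1\cdots B_n)\in\cG$ for every finite sequence of its members, with repetitions allowed. A block $B$ is safe if $\{B\}$ is. Adding products or sub-blocks of members keeps a set safe.

For distinct vertices $x,y$ of a block, define
\[\delta(x,y)=A(x,y)+\beta(\lambda x,\lambda y),\]
and write $x\to y$ if $\delta(x,y)=1$. The labels and $\delta$ determine the block, and
\[\delta(x,y)+\delta(y,x)=\sigma(\lambda x,\lambda y).\]
Thus two vertices with non-orthogonal labels are joined by exactly one arc, and two vertices with orthogonal labels by both arcs or neither.

The next operation is our main tool. On the digraph, it is the directed local complementation of Bouchet~\cite{Bouchet} followed by a deletion.

\begin{lemma}\label{lem:eliminate}
For every vertex $s$ of a block $B$, there is a block $B/s$ on $V(B)\setminus\{s\}$ given by
\[\lambda'x=\lambda x+\delta(s,x)\,\lambda s,\qquad \delta'(x,y)=\delta(x,y)+\delta(x,s)\,\delta(s,y).\]
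A safe set containing $B$ remains safe when $B/s$ is added.
\end{lemma}
\begin{proof}
Put $t=\lambda s$ and $\varepsilon=\beta(t,t)$. Let $s'$ be a one-vertex block with label $t$; it is a copy of a sub-block of $B$. It suffices to show that $\Gamma(C\,(B/s)\,C')$ is a vertex-minor of $\Gamma(C\,s'B\,C')$ for all blocks $C,C'$.

Apply Lemma~\ref{lem:schur} to $\{s',s\}$ with
$M=M^{-1}=\left(\begin{smallmatrix}1+\varepsilon&\varepsilon\\ \varepsilon&1+\varepsilon\end{smallmatrix}\right)$.
For every other vertex $x$, put $a_x=A(s',x)$ and $c_x=A(s',x)+A(s,x)$. The adjacency of $x$ and $y$ changes by
\[a_xc_y+c_xa_y+(1+\varepsilon)c_xc_y.\]
Outside $B$ we have $c_x=0$, so adjacencies outside $B$ do not change. For $x\in B$ we have $a_x=\beta(t,\lambda x)$ and $c_x=\delta(s,x)$. The adjacency between $x\in B$ and $y\notin B$ changes by $c_xa_y$, which is the effect of adding $c_xt$ to the label of $x$. For $x,y\in B$, the value of $\beta$ on the labels changes by $c_xa_y+c_y\beta(\lambda x,t)+\varepsilon c_xc_y$. Therefore $\delta(x,y)$ changes by
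$c_y(a_x+c_x+\beta(\lambda x,t))=\delta(s,y)\delta(x,s)$.
\end{proof}

We say that $B/s$ is obtained by \emph{eliminating} $s$. For the rest of this section, fix a frame and a safe block. A block is \emph{derived} if it can be built from this block by taking products, sub-blocks, and eliminations. The set of derived blocks is safe. A vector is \emph{available} if it is the label of a vertex in a derived block.

\begin{lemma}\label{lem:available}
The following hold.
\begin{enumerate}[(1)]
\item If $x_0\to x_1\to\cdots\to x_n$ is a path in a derived block, and there is no arc $x_i\to x_j$ with $j>i+1$, then $\lambda x_0+\cdots+\lambda x_n$ is available.
\item If $s$ and $t$ are available and $\sigma(s,t)=1$, then $s+t$ is available.
\item If $a,v_1,\ldots,v_n$ are available, the $v_i$ are pairwise orthogonal, and $\sigma(a,v_i)=1$ for all $i$, then every vector in $a+\spn(v_1,\ldots,v_n)$ is available.
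\end{enumerate}
\end{lemma}
\begin{proof}
For (1), restrict to the path and eliminate $x_0$. This adds $\lambda x_0$ to the label of $x_1$, changes no other label, and changes only arcs entering $x_1$. Now use induction. For (2), apply (1) to a product of two one-vertex blocks. For (3), note that each $x$ in the given affine space has $\sigma(x,v_i)=1$ for all $i$, and apply (2) repeatedly.
\end{proof}

By (2), the available vectors are invariant under the transvections $x\mapsto x+\sigma(x,t)t$ with $t$ available. Our arguments are guided by the known description of the orbits of such maps~\cite{BH}, but do not depend on it.

\subsection{From many available vectors}

\begin{lemma}\label{lem:affine}
Let $E_0$ be a subspace of $E$ such that all vectors of a coset $a+E_0$ are available, and let $t_1,\ldots,t_n$ be available, where $n\ge0$. Then the map $x\mapsto(\zeta(x),\sigma(x,t_1),\ldots,\sigma(x,t_n))$ has rank at most $d$ on $E_0$.
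\end{lemma}
\begin{proof}
Take the product $B$ of one-vertex blocks whose labels are $t_1,\ldots,t_n$, then all vectors of $a+E_0$, and then $t_1,\ldots,t_n$ again. Let $T$ consist of the base and the first and last $n$ vertices of $B$. In $\Gamma(B)$, the neighborhood in $T$ of the middle vertex with label $x$ is a linear function of $x$, and it determines $\zeta(x)$ and every $\sigma(x,t_i)$. If the rank exceeded $d$, these neighborhoods would form an affine subspace of $\FF^T$ of dimension greater than $d$. Such a subspace projects onto all vectors on some $d+1$ coordinates, contrary to Lemma~\ref{lem:vc}.
\end{proof}

\begin{lemma}\label{lem:triple}
Let $n\ge2d+4$, let $t_1,\ldots,t_n$ be available and pairwise non-orthogonal, and let $\rho$ be orthogonal to all of them. Then $t_a+t_b+t_c+\rho$ is not available for any distinct $a,b,c$.
\end{lemma}
\begin{proof}
Each $t_i+t_j$ with $i\ne j$ is available. Its transvection swaps $t_i$ and $t_j$, and fixes $\rho$ and the other $t_l$. So if one vector $t_a+t_b+t_c+\rho$ is available, then all are. By Lemma~\ref{lem:available}(2), so are
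\[v_i=t_1+t_2+t_{2i+1}+t_{2i+2}+\rho\qquad(i\in[d+1]).\]
These vectors are pairwise orthogonal and $\sigma(t_1,v_i)=1$. Hence all of $t_1+\spn(v_1,\ldots,v_{d+1})$ is available. But $\sigma(v_i,t_{2j+1})=1$ exactly when $i=j$, for $i,j\in[d+1]$. This contradicts Lemma~\ref{lem:affine}.
\end{proof}

\subsection{From orthogonal labels}

Put $r=d+4h+1$.

\begin{lemma}\label{lem:orthogonal}
Let $u,v$ be vertices with the same label in a derived block, and let $y_1,\ldots,y_n$ be vertices of the block that distinguish them. If the labels $t_i=\lambda y_i$ are pairwise orthogonal, then $\zeta(t_1),\ldots,\zeta(t_n)$ span a space of dimension less than $r$.
\end{lemma}
\begin{proof}
Otherwise we may assume that $n=r$ and the $\zeta(t_i)$ are linearly independent. Put $p=\lambda u$. By Lemmas~\ref{lem:available}(3) and~\ref{lem:affine}, at most $d$ indices have $\sigma(p,t_i)=1$. Also $\delta(u,y_i)\ne\delta(v,y_i)$ for all $i$. By symmetry, we may therefore assume that $\delta(u,y_i)=\delta(y_i,u)=1$ for $i\in[2h+1]$.

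For distinct $i,j\in[2h+1]$, the vector $t_i+t_j$ is available. This follows from Lemma~\ref{lem:available}(1) if $y_i\to y_j$. If not, eliminating $u$ creates this arc and adds $p$ to both labels.

We work in $E_0=\spn(t_1,\ldots,t_{2h+1})$, and write vectors, $\beta$, and $\zeta$ as matrices in this basis. The form $\beta$ is symmetric on $E_0$, so $x\mapsto\beta(x,x)$ is linear there. On its kernel, of dimension at least $2h$, the form $\beta$ is alternating. Hence $\beta$ vanishes identically on some $h$-dimensional subspace $E_1$ of $E_0$. As $\zeta$ is injective on $E_1$, there are a basis $f_1,\ldots,f_h$ of $E_1$ and vertices $z_1,\ldots,z_h$ of $\Gamma$ such that $\zeta(f_a)$ has a $1$ at $z_b$ exactly when $a=b$.

Identify $V(H)$ with $\{z_1,\ldots,z_h\}$. Let $L$ be the sum of $f_af_b\tr+f_bf_a\tr$ over the pairs $\{z_a,z_b\}$ on which $H$ and $\Gamma$ disagree. Then $L\beta L=0$. Every symmetric matrix is a sum of matrices $xx\tr$ with $x$ of the form $t_i$ or $t_i+t_j$. Thus $L=TT\tr$ for a matrix $T$ whose columns are available. Let $B$ be the product of one-vertex blocks labeled by these columns.

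The matrix $N=T\tr\beta T$ agrees with the adjacency matrix of $B$ off the diagonal, and $N^3=T\tr\beta L\beta L\beta T=0$. So $M=I+N$ has inverse $I+N+N^2$, and
\[TM^{-1}T\tr=L+L\beta L+L\beta L\beta L=L.\]
Applying Lemma~\ref{lem:schur} to $V(B)$ in $\Gamma(B)$ therefore adds $\zeta L\zeta\tr$ to the adjacency matrix of $\Gamma$. The result induces $H$ on $\{z_1,\ldots,z_h\}$, a contradiction.
\end{proof}

\section{Towers}\label{sec:towers}

Let $U$ be a nonempty set of vertices of $G\in\cG$. A \emph{shell} around $U$ is a pair $(Y,Z)$ of disjoint subsets of $V(G)\setminus U$ with the following properties. Every vertex of $Z$ is pure to $U$. Every $y\in Y$ has a \emph{guard}, that is, a vertex $z\in Z$ with $A(z,y)\ne A(z,U)$. Finally, either
\begin{enumerate}[(a)]
\item $Z$ contains a vertex complete to $U$ and a vertex anticomplete to $U$, or
\item all vertices of $Z$ are anticomplete to $U$, and there is a leveling $L_0,\ldots,L_t$ with $t\ge1$, $Y=L_t$, and $Z=L_0\cup\cdots\cup L_{t-1}$.
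\end{enumerate}
A \emph{tower} of \emph{height} $m\ge0$ with \emph{core} $U$ is a sequence $(Y_1,Z_1),\ldots,(Y_m,Z_m)$ in which $(Y_i,Z_i)$ is a shell around
\[U_i=U\cup\bigcup_{j>i}(Y_j\cup Z_j).\]
Towers are always taken in graphs of $\cG$. Omitting shells, or replacing $U$ by a nonempty subset, gives another tower. Two distinct vertices of $U$ are \emph{far} if, for every $i\in[m]$, some vertex of $Y_i$ distinguishes them. The \emph{graph of the tower} has vertex set $U$, and its edges are the edges of $G$ whose ends are far.

We mark the vertices of $U$ by $0$ and those of $Y_i$ by $i$. Consider a frame with empty base, and a block $B$ whose vertices have marks in $\{0,\ldots,m\}$. We call $B$ \emph{persistent} if, for every $n$, some tower of height $m$ contains the product of $n$ copies of $B$ as an induced subgraph, with marks preserved. Persistent blocks are safe, and their sub-blocks are persistent.

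\subsection{Obtaining non-orthogonal labels}

\begin{proposition}\label{prop:nonorth}
There is a constant $m_0$ with the following property. Suppose that a persistent block contains vertices $u,v$ with mark $0$ and the same label, and vertices $y_1,\ldots,y_{m_0}$ with distinct positive marks that distinguish $u$ and $v$. Then the labels of $y_1,\ldots,y_{m_0}$ are not pairwise orthogonal.
\end{proposition}
\begin{proof}
Let $\ell=2r$. Choose $\ell'$ so that every $8$-coloring of the pairs from $[\ell']$ has a homogeneous set of size $\ell+1$, and put $m_0=2(r+2\ell')$. Suppose that the labels are pairwise orthogonal. Omit all other vertices of the block and all other shells. Whenever we omit shells, we renumber the rest in order, so that $y_i$ has mark $i$.

We have towers containing arbitrarily many copies of the block. We call these copies \emph{columns}, and write $x^\nu$ for the copy of $x$ in column $\nu$. We will repeatedly discard columns, always keeping their number unbounded over our family of towers. When there are finitely many alternatives, we may thus assume that the same one holds for all towers in the family. In particular, we keep $r+2\ell'$ shells that all satisfy (a) or all satisfy (b).

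We will also use the following step. Suppose that we have added a bounded number of named vertices to each column, and chosen a bounded number of named vertices outside the columns. Suppose that $u^\nu$ and $v^\nu$ are not distinguished by any named vertex outside column $\nu$. By Ramsey's theorem, we may assume that all adjacencies among named vertices depend only on their names and on the relative order of their columns. These adjacencies define a frame with one basis vector for each name in a column, except that $u$ and $v$ share one. Its base consists of the chosen outside vertices, and a column is a safe block in it. We call this step \emph{homogenizing}, and denote the resulting labels of $u$ and $y_i$ by $p$ and $t_i$.

Choose a guard $w_i^\nu\in Z_i$ of each $y_i^\nu$. For $\mu<\nu$, record whether $w_i^\mu$ guards $y_i^\nu$ and whether $w_i^\nu$ guards $y_i^\mu$. By Ramsey's theorem, we may assume that each shell $i$ is either
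\begin{itemize}
\item \emph{shared}: one vertex $z_i\in Z_i$ guards every $y_i^\nu$, or
\item \emph{private}: $w_i^\mu$ guards $y_i^\nu$ only if $\mu=\nu$.
\end{itemize}

Suppose that $r+1$ shells are shared. Keep these, and homogenize with the vertices $z_i$ as the base. The $t_i$ are still pairwise orthogonal. The vector $\zeta(t_i+p)$ has a $1$ at $z_i$. It has a $0$ at $z_j$ for $j<i$, because $z_j$ is pure to $U_j$. These $r+1$ vectors are thus independent, so the $\zeta(t_i)$ span a space of dimension at least $r$. This contradicts Lemma~\ref{lem:orthogonal}.

Hence we may keep $2\ell'$ private shells. The vertices $w_i^\nu$ are then distinct, and we add each to its column.

\begin{claim}\label{cl:private}
After keeping $\ell'$ of the shells, we can obtain a frame and a safe block on $u,v$ and the vertices $y_i,w_i$, with labels $p,p,t_i,s_i$ respectively, such that
\begin{enumerate}[(1)]
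\item every $y_i$ distinguishes $u$ and $v$,
\item $\delta(w_i,y_i)=\delta(y_i,w_i)=1$,
\item $\delta(w_i,x)=\delta(x,w_i)=0$ for $x\in\{u,v\}\cup\{y_j,w_j:j>i\}$, and
\item the vectors $\zeta(s_i)$ are linearly independent.
\end{enumerate}
\end{claim}
\begin{clproof}
Properties (1)--(3) hold after homogenizing with any base inside $\bigcup Z_i$. Indeed, $w_i^\nu$ is pure to $U_i$, and guards $y_i^\nu$ but no other copy of $y_i$. It remains to arrange (4).

Suppose that the shells satisfy (a). Choose $z_i^0,z_i^1\in Z_i$, anticomplete and complete to $U_i$ respectively. Discard the columns that contain one of these vertices, and homogenize with these vertices as the base. The sum of the coordinates of $\zeta(s_j)$ at $z_i^0$ and $z_i^1$ is $1$ if $i<j$. It is $0$ if $i>j$, since $w_j^\nu$ is pure to $U_j$. For odd $i$ and even $j$, these sums form a nonsingular triangular matrix. So we keep the even shells.

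Suppose that the shells satisfy (b), and delete all vertices outside the tower. Let $L_0,\ldots,L_t$ be the leveling of shell $i$. The distinct vertices $w_i^\nu$ lie in $L_{t-1}$, so $t\ge2$. Put $Z_i^\circ=L_0\cup\cdots\cup L_{t-2}$. By Lemma~\ref{lem:hub}, after local complementations in $Z_i^\circ$ and discarding columns, some $z_i\in Z_i^\circ$ is adjacent to every $w_i^\nu$.

All neighbors of vertices of $Z_i^\circ$ lie in $Z_i\cup Y_1\cup\cdots\cup Y_{i-1}$. This stays true during these local complementations, so only adjacencies inside that set change. In particular, no adjacency changes at a vertex of $U$, at a vertex of $Z_j$ with $j\ne i$, or between $Z_i$ and $Y_i\cup U_i$. We can therefore treat the shells one after another and then homogenize, with the vertices $z_i$ as the base, and (1)--(3) still hold. Now $z_i$ is adjacent to $w_j^\nu$ exactly when $i=j$, which gives (4).
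\end{clproof}

The $t_i$ in Claim~\ref{cl:private} need no longer be orthogonal. By the choice of $\ell'$, we can keep $\ell$ indices so that
\[\sigma(t_i,s_j)=a\quad\text{and}\quad\sigma(t_i,t_j)=b\quad\text{for all }i<j,\qquad \sigma(p,t_i)=c\quad\text{for all }i,\]
for some $a,b,c\in\FF$. By (2) and (3), each $s_i$ is orthogonal to $p$, to every $s_j$, and to $t_j$ for $j\ge i$.

If $a=1$, then all of $t_1+\spn(s_2,\ldots,s_\ell)$ is available by Lemma~\ref{lem:available}(3). As $\ell-1>d$, this contradicts Lemma~\ref{lem:affine}. So $a=0$, and each $s_i$ is orthogonal to all the remaining labels.

If $b=1$ or $c=1$, choose $x_0\in\{t_\ell,p\}$ with $\sigma(x_0,t_i)=1$ for all $i<\ell$. By (2), each $t_i+s_i$ is available. Let $x\in x_0+\spn(s_1,\ldots,s_{\ell-1})$ be available and let $i<\ell$. By Lemma~\ref{lem:available}(2), $x+t_i$ is available, and then so is $(x+t_i)+(t_i+s_i)=x+s_i$. So the whole coset is available, again contrary to Lemma~\ref{lem:affine}.

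Thus $\sigma$ vanishes on the span of the remaining labels. Eliminate $w_1,\ldots,w_\ell$. By (3), eliminating one $w_i$ changes neither the labels of $u$, $v$, and the other $w_j$, nor the arcs at these vertices. So each $y_i$ still distinguishes $u$ and $v$, and its new label is
\[t_i'=t_i+s_i+\sum_{j>i}\delta(w_j,y_i)\,s_j.\]
The $2r$ vectors $\zeta(t_i+t_i')$ are independent by (4). Hence the $\zeta(t_i)$ or the $\zeta(t_i')$ span a space of dimension at least $r$, contrary to Lemma~\ref{lem:orthogonal}.
\end{proof}

\subsection{From non-orthogonal labels to a coloring}

Bondy~\cite{Bondy} proved that a strongly connected orientation of a complete multipartite graph with at least three parts contains a directed triangle. So if an orientation of a complete multipartite graph has no directed triangle, then each strong component meets at most two parts. We number the strong components so that all arcs between different components go from smaller to larger numbers. The \emph{position} of a vertex is the number of its component.

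Put $k=\max\{2d+4,41\}$.

\begin{proposition}\label{prop:line}
Consider a frame with empty base and vectors $p,t_1,\ldots,t_k$ such that the $t_i$ are pairwise non-orthogonal and $\sigma(p,t_i)$ does not depend on $i$. Let $B$ be a block partitioned into nonempty sets $P,Y_1,\ldots,Y_k$, whose vertices have labels $p,t_1,\ldots,t_k$ respectively. Suppose that every sub-block with at most $k+7$ vertices is safe. Let $F$ be the graph on $P$ formed by the edges of $B[P]$ whose ends are distinguished by a vertex of each $Y_i$. Then $\chi(F)\le106\,\omega(P)^4$.
\end{proposition}
\begin{proof}
Put $\omega=\omega(P)$ and $Y=\bigcup Y_i$, and say that the vertices of $Y_i$ have \emph{kind} $i$. Any six vertices lie in a safe sub-block in which all of $p,t_1,\ldots,t_k$ occur as labels. We apply Section~\ref{sec:manufacturing} to such sub-blocks. Note that $\delta(u,v)=A(u,v)+\beta(p,p)$ for $u,v\in P$.

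\medskip
\noindent\textbf{Case 1.} $\sigma(p,t_i)=1$ for all $i$.

By Lemma~\ref{lem:triple}, no sum of three distinct members of $\{p,t_1,\ldots,t_k\}$ is available. The arcs between different sets among $P,Y_1,\ldots,Y_k$ orient a complete multipartite graph. By Lemma~\ref{lem:available}(1), it has no directed triangle. Define positions as above.

For $u,v\in P$, write $u\prec v$ if $u$ has the smaller position and vertices of at least two kinds lie strictly between them. This is a partial order. If $uv\in E(F)$, then each $Y_i$ contains a vertex $y$ with $u\to y\to v$ or $v\to y\to u$. At most two of these $k$ vertices share a strong component with $u$ or $v$, so $u$ and $v$ are comparable.

Suppose that $u\prec v\prec w$, that $uv$ and $vw$ are edges of $B$, and that $uw$ is not. Choose $y\in Y_a$ strictly between $u$ and $v$, and $y'\in Y_b$ strictly between $v$ and $w$, with $a\ne b$. Lemma~\ref{lem:available}(1) applies to the path
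\[y'\to w\to v\to u\to y\ \text{ if }\beta(p,p)=0,\qquad v\to y'\to w\to u\to y\ \text{ if }\beta(p,p)=1.\]
So $p+t_a+t_b$ is available, a contradiction. Hence the relation ``$u\prec v$ and $uv\in E(B)$'' is a partial order. Its chains are cliques, and so $\chi(F)\le\omega$.

\medskip
\noindent\textbf{Case 2.} $\sigma(p,t_i)=0$ for all $i$.

As before, the arcs between vertices of $Y$ of different kinds form no directed triangle. We use them to define positions on $Y$. For $u\in P$, we have $\delta(u,x)=\delta(x,u)$ for all $x$, and we put $D(u)=\{y\in Y:\delta(u,y)=1\}$. If $uv\in E(F)$, then the symmetric difference $D(u)\triangle D(v)$ contains all $k$ kinds.

A \emph{triple} is a sequence $(y_1,y_2,y_3)$ in $Y$ with distinct kinds and strictly increasing positions. The \emph{trace} of $u\in P$ on it is $\{i:\delta(u,y_i)=1\}$.

\begin{claim}\label{cl:traces}
For every triple and all $u,v,w\in P$, the following hold.
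\begin{enumerate}[(i)]
\item The trace of $u$ is not $\{1,3\}$.
\item If $u,v$ have traces $\{1,2\},\{2,3\}$, then $\delta(u,v)=1$.
\item If $u,v$ have traces $\{1,2,3\},\{2\}$ or traces $\{1\},\{3\}$, then $\delta(u,v)=0$.
\item Suppose that $u,v,w$ have traces $\{1\},\{1,2\},\{1,2,3\}$ or traces $\{3\},\{2,3\},\{1,2,3\}$. If $\delta(u,v)=\delta(v,w)$, then $\delta(u,w)$ has the same value.
\end{enumerate}
\end{claim}
\begin{clproof}
We prove this more generally in derived blocks. We assume only that $y_1\to y_2\to y_3$ and $y_1\to y_3$, that the labels of $y_1,y_2,y_3$ are three distinct $t_i$ modulo $p$, and that $u,v,w$ have labels in $\{0,p\}$. Eliminating $u$ preserves these conditions on labels. It reverses the arcs within the trace of $u$. It adds the trace of $u$, modulo $2$, to the trace of $v$ if $\delta(u,v)=1$, and likewise for $w$. It changes $\delta(v,w)$ only if $\delta(u,v)=\delta(u,w)=1$.

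In each case, suppose that the statement fails and eliminate $u$. In (i) we get a directed triangle on $y_1,y_2,y_3$. This contradicts Lemmas~\ref{lem:available}(1) and~\ref{lem:triple}, with $\rho\in\{0,p\}$. In (ii) the order becomes $y_2,y_1,y_3$, and $v$ violates (i). In (iii) the vertex $y_2$ stays in the middle and $v$ gets trace $\{1,3\}$, violating (i). In (iv) the pair $v,w$ violates (ii) if $\delta(v,w)=0$, and violates (iii) if $\delta(v,w)=1$.
\end{clproof}

Go through the strong components in order and group them into \emph{cells}, closing a cell as soon as it contains at least four kinds. Number the cells consecutively. Every cell has at most five kinds, and every cell except possibly the last has at least four.

Call $u\in P$ \emph{wide} if $D(u)$ contains more than $20$ kinds. Since $k>40$, the other vertices are independent in $F$. For wide $u$, let $f(u)$ and $g(u)$ be the numbers of the first and last cells meeting $D(u)$. Then $g(u)-f(u)\ge4$.

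\begin{claim}\label{cl:cells}
If $u$ is wide and $f(u)+2\le j\le g(u)-2$, then cell $j$ is contained in $D(u)$.
\end{claim}
\begin{clproof}
Choose $y^-,y^+\in D(u)$ in cells $f(u),g(u)$ respectively, and call their kinds \emph{special}. First let $y$ lie in a cell strictly between these two and have a non-special kind. Choose $y'\in D(u)$ whose kind is not special and does not occur in the strong component of $y$. Then $(y^-,y,y')$ or $(y',y,y^+)$ is a triple, so $y\in D(u)$ by Claim~\ref{cl:traces}(i).

Now let $y$ lie in cell $j$ and have a special kind. Cells $j-1$ and $j+1$ each contain at least two non-special kinds. So $y$ is the middle of a triple whose ends lie in $D(u)$, and again $y\in D(u)$.
\end{clproof}

Assign to each wide $u$ a residue modulo $5$ different from those of $f(u)$, $f(u)+1$, $g(u)-1$, and $g(u)$. Fix a residue, and let $P'$ be the set of vertices assigned to it. It suffices to prove that $\chi(F[P'])\le21\omega^4$.

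Call the cells with this residue, other than the last cell, \emph{points}. For $u\in P'$, let $I(u)$ be the set of points between cells $f(u)$ and $g(u)$. This is a nonempty interval of points. By Claim~\ref{cl:cells}, $D(u)$ contains every point of $I(u)$, and it is disjoint from all other points. Suppose that $I(u)=I(v)$. Then $D(u)\triangle D(v)$ lies in the four cells before the first point of $I(u)$ and the four cells after its last point. It has at most $40$ kinds, so $uv\notin E(F)$.

Renumber the points consecutively and write $I(u)=\{a_u+1,\ldots,b_u\}$, where $a_u<b_u$. Any three points have representatives of distinct kinds. So Claim~\ref{cl:traces} gives the following for $u,v,w\in P'$.
\begin{itemize}
\item If $a_u<a_v<b_u<b_v$ (the pair \emph{crosses}), then $\delta(u,v)=1$.
\item If $a_u<a_v<b_v<b_u$ (the pair is \emph{nested}) or $b_u<a_v$, then $\delta(u,v)=0$.
\item If $I(u)\subsetneq I(v)\subsetneq I(w)$ all have the same left end or all have the same right end, and $uv,vw\in E(B)$, then $uw\in E(B)$.
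\end{itemize}
By the last statement, the edges $uv$ of $F[P']$ with $a_u=a_v$ join comparable elements of a partial order whose chains are cliques. The same holds for those with $b_u=b_v$. So these two sorts of edges together form an $\omega^2$-colorable graph. We color the graph of the remaining edges with $21\omega^2$ colors.

Suppose that $\beta(p,p)=0$. Then each remaining edge either crosses or has the form $uv$ with $b_u=a_v$. The crossing pairs form a subgraph of $B[P']$. This is a circle graph, since chords with a common end can be moved slightly so that they do not cross. Color it with $7\omega^2$ colors by Theorem~\ref{thm:circle}. Within one color class, the pairs $\{a_u,b_u\}$ are the edges of an outerplanar graph. Take a $3$-coloring of that graph, and give $u$ the color of $a_u$ as a second color. If $u,v$ are in the class and $b_u=a_v$, then their second colors differ.

Suppose that $\beta(p,p)=1$. Then each remaining edge either is nested or has the form $uv$ with $b_u\le a_v$. Nesting is a partial order whose chains are cliques. The relation $b_u\le a_v$ is a partial order in which the alternate members of a chain form a clique. So $\omega\cdot2\omega$ colors suffice.
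\end{proof}

\subsection{Coloring a tower of large height}

Call an integer $m\ge0$ \emph{good} if there is a positive integer $c$ such that the graph $F$ of every tower of height $m$ satisfies $\chi(F)\le\omega(U)^c$, where $U$ is the core.

\begin{proposition}\label{prop:tall}
Some integer $m$ is good.
\end{proposition}
\begin{proof}
Choose $m$ so that every graph on $m$ vertices has an independent set of size $m_0$ or a clique of size $2k$. Put
\[K=m+2+\binom mk2^{(k+1)^2}(k+7),\]
and consider the finitely many patterns with at most $K$ vertices and marks in $\{0,\ldots,m\}$. Call such a pattern \emph{frequent} if towers of height $m$ contain arbitrarily many independent copies of it, and \emph{rare} otherwise. There is a constant $n$ such that no tower of height $m$ has $n$ independent copies of a rare pattern.

Take a tower of height $m$ with core $U$ and graph $F$. We may assume that $\omega=\omega(U)\ge2$. By Lemma~\ref{lem:repetition}, there is a set $S$ of size at most a constant such that every copy of a rare pattern is split by a vertex of $S$. Partition the marked vertices outside $S$ into \emph{types} according to their marks and their neighbors in $S$. The number of types is at most a constant $N$. Let $E$ be the vector space with the types as a basis, and label each of these vertices by its type.

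\begin{claim}\label{cl:persistent}
Every set $Q$ of at most $K$ marked vertices outside $S$ induces a persistent block for some bilinear form $\beta$ on $E$.
\end{claim}
\begin{clproof}
Regard $Q$ as a pattern in which vertices of the same type are equivalent. No vertex of $S$ splits $Q$, so this pattern is frequent. Between two independent copies, the adjacency of two vertices depends only on their equivalence classes. It is therefore given by one of finitely many bilinear forms on $E$. By Ramsey's theorem, there are arbitrarily long sequences of copies in which all pairs give the same form, and one form occurs for unboundedly many lengths.
\end{clproof}

Fix types $P\subseteq U$ and $Y_i'\subseteq Y_i$ for $i\in[m]$, and denote the corresponding basis vectors by $p$ and $t_i$. Let $F'$ be the graph on $P$ formed by the edges whose ends are distinguished by a vertex of each $Y_i'$. We show that $\chi(F')\le106\omega^4$.

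Suppose not. Choose an edge $uv$ of $F'$ and vertices $y_i\in Y_i'$ that distinguish its ends. A \emph{candidate} is a $k$-element set $I\subseteq[m]$ with a bilinear form on $\spn(p,t_i:i\in I)$ for which these $t_i$ are pairwise non-orthogonal and all have the same value of $\sigma(p,t_i)$. By Proposition~\ref{prop:line}, for each candidate there is a set of at most $k+7$ vertices of $P\cup\bigcup_{i\in I}Y_i'$ that is not safe for its form. Let $Q$ consist of one such set for each candidate, together with $u,v,y_1,\ldots,y_m$. Then $|Q|\le K$.

Take $\beta$ from Claim~\ref{cl:persistent}. By Proposition~\ref{prop:nonorth}, no $m_0$ of the $t_i$ are pairwise orthogonal. So $2k$ of them are pairwise non-orthogonal, and $k$ of those have the same value of $\sigma(p,t_i)$. With the restriction of $\beta$, these give a candidate. Its unsafe set is a sub-block of the persistent block $Q$, a contradiction.

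No vertex of $S$ distinguishes two vertices of $P$. So $F[P]$ is the union of at most $N^m$ graphs $F'$. Therefore $\chi(F)\le|S|+N(106\omega^4)^{N^m}$, which is at most a constant power of $\omega$.
\end{proof}

\subsection{Reducing the height}

\begin{proposition}\label{prop:descent}
If $m\ge0$ and $m+1$ is good, then $m$ is good.
\end{proposition}
\begin{proof}
Let $c$ be an exponent for height $m+1$. Take a tower of height $m$ with core $U^*$ and graph $F^*$, and assume that $\omega=\omega(U^*)\ge2$. Fix a maximal clique of $G[U^*]$. Every other vertex of $U^*$ is non-adjacent to one of its at most $\omega$ members. So it suffices to bound $\chi(F)$ by a fixed polynomial in $\omega$, where $F=F^*[U]$ and some $z\in U^*\setminus U$ is anticomplete to the nonempty set $U\subseteq U^*$.

We build a rooted tree of subsets of $U$ with root $U$. The children of a node $X$ are defined as follows.
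\begin{itemize}
\item If $|X|=1$, its only child is a copy of $X$.
\item If $|X|\ge2$ and $X$ is a module of $G[U]$, its children are $\{v\}$ and $X\setminus\{v\}$ for some $v\in X$.
\item Otherwise, its children are the classes of vertices of $X$ with the same neighbors in $U\setminus X$.
\end{itemize}
All nodes of sufficiently large depth are singletons. By construction,
\begin{equation}\label{eq:pure}
\text{every vertex of $U\setminus X$ is pure to every child of $X$.}
\end{equation}
Applying this on both sides shows that
\begin{equation}\label{eq:pair}
\text{between two nodes of equal depth with different parents, $G$ has all edges or none.}
\end{equation}
Let $F_X$ be the graph on $X$ formed by the edges of $F$ between different children of $X$.

\begin{claim}\label{cl:node}
For every node $X$ and every nonempty $X'\subseteq X$, we have $\chi(F_X[X'])\le\omega(X')^c$.
\end{claim}
\begin{clproof}
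This is clear if $X$ has at most two children, since $F_X$ is then bipartite. Otherwise $X$ is not a module. Let $X_0$ be its nearest ancestor that is a module, and let $X_0,X_1,\ldots,X_{t+1}=X$ be the path from $X_0$ to $X$. Put $L_i=X_i\setminus X_{i+1}$ for $0\le i\le t$. Then $L_0$ is a single vertex. No other vertex of $U\setminus X_1$ distinguishes two vertices of $X_1$, so $X_1$ has two children and $t\ge1$.

By \eqref{eq:pure}, each vertex of $L_i$ is pure to $X_{i+2}$ for $0\le i\le t-1$. For $1\le i\le t+1$, vertices in different children of $X_i$ are distinguished by a vertex of $U\setminus X_i$, which lies in $L_{i-1}$ by \eqref{eq:pure}. In particular, for $1\le i\le t$ and $y\in L_i$, some $w\in L_{i-1}$ satisfies $A(w,y)\ne A(w,X)$.

Put $Y=L_t$ and $Z=L_0\cup\cdots\cup L_{t-1}$. If all vertices of $Z$ are anticomplete to $X$, then $L_0,\ldots,L_t$ is a leveling, and $(Y,Z)$ is a shell around $X'$ satisfying (b). Otherwise $(Y,Z\cup\{z\})$ is a shell around $X'$ satisfying (a). The new shell lies in $U^*$, so appending it gives a tower of height $m+1$ with core $X'$. Vertices in different children of $X$ are distinguished by a vertex of $Y$. Hence the graph of this tower contains $F_X[X']$.
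\end{clproof}

Below, ``far'' refers to the original $m$ shells. Put $q=m\omega^c+1$ and $M=(m+1)(q\omega)^e$. Call a node \emph{rich} if it contains $q$ pairwise far vertices that are independent in $G$, and \emph{poor} otherwise.

Let $X$ be poor, and let $R$ be a maximal set of pairwise far vertices in $X$. Theorem~\ref{thm:eh} gives $|R|\le(q\omega)^e$. Each vertex of $X\setminus R$ has the same neighbors in some $Y_i$ as some member of $R$. Vertices with the same neighbors in $Y_i$ are non-adjacent in $F$. Thus $\chi(F[X])\le M$. We define
\[\wt(X)=\begin{cases}M&\text{if $X$ is poor,}\\ M\omega\cdot\omega(X)&\text{if $X$ is rich.}\end{cases}\]

For $j\in\{0,1,2\}$, let $F^j$ be the union of the graphs $F_X$ over the nodes of depth $j$ modulo $3$. Then $F=F^0\cup F^1\cup F^2$, and no edge of $F^j$ joins two nodes of depth $j$. Fix a node of depth $j$. Starting from it, form a finite tree by passing from each node to its great-grandchildren, and stopping at poor nodes and singletons. The edges of $F^j$ between different great-grandchildren of such a node $X$ are exactly those of $F_X$. We verify the hypotheses of Lemma~\ref{lem:substitution} for this tree.

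The condition on leaves holds. Let $X$ be a non-leaf node, so $X$ is rich. Every great-grandchild $x$ satisfies $\wt(x)\le M\omega\cdot\omega(x)\le\wt(X)$. If an edge of $F_X$ joins great-grandchildren $x$ and $x'$, then $G$ has all edges between them by \eqref{eq:pair}. So $\omega(x)+\omega(x')\le\omega(X)$, and condition (1) follows.

For $\tau\ge\omega$, condition (2) follows from Claim~\ref{cl:node}. Let $1\le\tau<\omega$, and call a great-grandchild $x$ \emph{heavy} if $\wt(x)>\wt(X)/\tau$. We may assume that one exists. As $\wt(X)/\tau>M$, each heavy $x$ is rich and has $\omega(x)>\omega(X)/\tau$. For each grandchild $C$ of $X$ with a heavy child, choose one such child $x_C$. Choose also a set $R_C\subseteq x_C$ of $q$ pairwise far vertices that is independent in $G$. Let $R$ be the union of the sets $R_C$.

A clique of $G[R]$ has at most one vertex in each $R_C$. By \eqref{eq:pair}, $G$ has all edges between the corresponding sets $x_C$. Hence $\omega(R)<\tau$. By Claim~\ref{cl:node}, $F_X[R]$ has a coloring with at most $\tau^c<\omega^c$ colors. Some color occurs on at least $m+1$ vertices of $R_C$, and we assign that color to $C$.

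Suppose that an edge of $F_X$ joins two of these grandchildren, $C$ and $C'$. They have different parents, so $G$ has all edges between them. Take $u\in R_C$ with the color assigned to $C$. For each $i\in[m]$, at most one vertex of $R_{C'}$ has the same neighbors in $Y_i$ as $u$. So some $v\in R_{C'}$ with the color assigned to $C'$ is far from $u$. Then $uv\in E(F_X)$, and the colors assigned to $C$ and $C'$ differ. Giving every vertex of $C$ the color assigned to $C$ proves condition (2).

Lemma~\ref{lem:substitution} gives $\chi(F^j)\le(M\omega^2)^{2c+3}$ for each $j$. So $\chi(F)\le(M\omega^2)^{6c+9}$, a polynomial in $\omega$.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
For every graph $H$, there is an integer $c$ such that every graph $G$ with no $H$ vertex-minor satisfies $\chi(G)\le\omega(G)^c$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:tall}, some $m$ is good. Applying Proposition~\ref{prop:descent} $m$ times shows that $0$ is good. Every nonempty $G\in\cG$ is the graph of the tower of height $0$ with core $V(G)$.
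\end{proof}

No single exponent works for all $H$, even with a multiplicative factor depending on $H$. Bonamy and Pilipczuk~\cite{BP} showed this for classes of bounded rank-width. The standard construction by lexicographic powers also shows it for wheels.

\begin{proposition}\label{prop:lower}
For every positive integer $c$, there is a wheel $W$ such that $\chi(G)/\omega(G)^c$ is unbounded on the graphs with no $W$ vertex-minor.
\end{proposition}
\begin{proof}
By a theorem of Erd\H os~\cite{Erdos}, there is a triangle-free graph $T$ with $s\ge3$ vertices and independence number $\alpha<s/2^c$. Let $G_0$ be a single vertex, and obtain $G_{j+1}$ by substituting a copy of $G_j$ for every vertex of $T$. Then $\omega(G_j)=2^j$ and $\chi(G_j)\ge(s/\alpha)^j$, so the ratio is unbounded.

Let $X$ be a set of $s+2$ vertices of $G_j$. Among the copies of $G_0,\ldots,G_j$ in the construction, take a smallest one containing at least two vertices of $X$. It is a module and contains at most $s$ vertices of $X$. So $G_j$ has a cut whose adjacency matrix has rank at most $1$, with at least two vertices of $X$ on each side. Local complementation preserves this rank~\cite{Oum}, and a cycle of length at least five has no such cut. Hence the cycle of length $s+2$ is not a vertex-minor of $G_j$, and neither is the wheel with this rim.
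\end{proof}

\end{document}
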